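\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Rm}{\mathrm{Rm}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Soap bubbles in Ricci-flat manifolds]{On the Soap Bubble Theorem in \\ asymptotically conical Ricci-flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The end of a non-flat, asymptotically conical, Ricci-flat manifold is foliated by hypersurfaces of constant mean curvature. By a theorem of Chodosh, Eichmair and Volkmann, the leaves bound the isoperimetric regions of large volume. We ask whether, as in Alexandrov's theorem, they are the only large closed embedded hypersurfaces of constant mean curvature.

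We prove that this is so if the curvature tensor of the asymptotic cone vanishes nowhere: such a hypersurface, if connected, is a leaf as soon as its mean curvature is small or it avoids a fixed compact set. No stability, area bound or rate of convergence to the cone is assumed. The result covers the metrics of Stenzel and of Bryant and Salamon.

For flat cones, we prove uniqueness among the hypersurfaces that enclose a fixed compact set, in a class of spaces that contains the Eguchi--Hanson space and all Kronheimer's gravitational instantons.
\end{abstract}

\maketitle

\section{Introduction}

Round spheres are the only closed connected hypersurfaces of constant mean curvature embedded in $\RR^N$. This is Alexandrov's \emph{Soap Bubble Theorem} \cite{Al}. Its extensions to curved spaces, notably those of Montiel \cite{Mo} and Brendle \cite{Br}, rest on an exact warped product structure. That structure supplies a conformal vector field, and with it a Minkowski formula.

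Many important spaces have such a structure only at infinity. A complete manifold $(M,g)$ of dimension $N$ is \emph{asymptotically conical} if, outside a compact set, it is diffeomorphic to the end of a cone
$$
\cC=(0,\infty)\times L,\qquad g_\cC=dr^2+r^2g_L,
$$
over a closed connected manifold $L$, and
\begin{equation}\label{AC}
r^j\,|\na^j(g-g_\cC)|\to0\quad\mbox{as } r\to\infty,\qquad j=0,\dots,4,
\end{equation}
where derivatives and norms are those of $g_\cC$. \emph{Throughout this paper, $M$ is connected, asymptotically conical, Ricci-flat and not flat}; in particular, $N\ge4$.

In analogy with the work of Huisken and Yau \cite{HY}, Chodosh, Eichmair and Volkmann \cite{CEV} showed that the end of $M$ has a \emph{canonical foliation} by hypersurfaces of constant mean curvature, and that the leaves bound the only isoperimetric regions of large volume. In dimension $3$, for cones with non-negative curvature and no flat regions, they also characterized the leaves among the \emph{stable} surfaces that are far out but not far off-center. Antonelli, Pozzetta and Semola \cite{APS} proved uniqueness of isoperimetric regions for most large volumes, assuming non-negative Ricci curvature, Euclidean volume growth and quadratic curvature decay.

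These results concern minimizers or stable critical points of the area. They leave open the question that corresponds to Alexandrov's theorem: \emph{are the leaves the only large closed embedded hypersurfaces of constant mean curvature in $M$?} To our knowledge, the answer was not known even for the Eguchi--Hanson space.

The competitors to be excluded are clusters of almost round spheres of some radius $R$, joined by small necks. Their number is not bounded a priori. It is known that a small sphere is driven, to leading order, by the scalar curvature (see \cite{Ye,PX}). Here that term vanishes, and so does the Ricci term in Reilly's formula. What remains is quadratic in the curvature tensor, of relative size at most $(R/r)^4$. This may be far smaller than the error in \eqref{AC}.

We give two affirmative answers. In Theorem \ref{thm:main} we suppose that
\begin{equation}\label{nonflat}
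\mbox{the curvature tensor of $\cC$ vanishes nowhere,}
\end{equation}
and prove that every closed connected embedded hypersurface of non-zero constant mean curvature is a leaf, provided that its mean curvature is small or that it avoids a fixed compact set. In Theorem \ref{thm:ALE} we treat the opposite case, in which $\cC$ is flat, that is, $M$ is asymptotically locally Euclidean (ALE). We assume that the curvature of $M$ has a non-zero leading term of order $r^{-N-2}$, and prove that every such hypersurface that encloses a fixed compact set is a leaf. Neither theorem has any assumption on stability, area or topology, or on the ratio of the outer and inner radii.

Like Reilly \cite{Re} and Ros \cite{Ro}, we work with the \emph{torsion function} of the domain $\Om$ bounded by the hypersurface $\Ga$:
\begin{equation}\label{torsion}
\De u=N\ \mbox{ in }\ \Om,\qquad u=0\ \mbox{ on }\ \Ga .
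\end{equation}
Let the mean curvature of $\Ga$ (the average of the principal curvatures) be $1/R$, and let $\nu$ be the outward normal. We set
\begin{equation}\label{deficit}
E=\na^2u-g,\qquad \de=R-u_\nu,\qquad
\cD=\int_\Om|E|^2+\frac{N-1}{R}\int_\Ga\de^2 .
\end{equation}
The proofs are based on the identities
\begin{equation}\label{fundamental}
\cD=(N-1)\int_\Ga\de=\int_\Om B:E+\int_\Ga\de\,B(\nu,\nu).
\end{equation}
Here, the colon is the scalar product of tensors, $\rho$ is any smooth function, and
\begin{equation}\label{def-B}
B=\na^2\rho-(\De\rho)\,g+(N-1)\,g .
\end{equation}
On a cone, $B=0$ for $\rho=r^2/2$. The first equality in \eqref{fundamental} is the Heintze--Karcher identity of Magnanini and Poggesi \cite{MP}, written for constant mean curvature in a Ricci-flat manifold.

It turns out that $\de\ge0$, so that $\cD$ controls $\de$ \emph{linearly}. We use this to show that the right-hand side of \eqref{fundamental}, although it looks linear in $E$ and $\de$, behaves like a quadratic quantity. Under \eqref{nonflat}, its part far from the center can then be absorbed by $\cD$. For a flat cone absorption fails, and we determine instead the sign of the contribution of each sphere.

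Section \ref{sec:identities} contains the proof of \eqref{fundamental} and some geometric preliminaries. In Section \ref{sec:estimates} we derive the estimates for $E$ and describe the limits of domains with small $\cD$. The uniqueness theorems are stated and proved in Section \ref{sec:uniqueness}.

\section{Integral identities for soap bubbles}\label{sec:identities}

We extend $r$ to a smooth positive function on $M$ and set $M_s=\{r<s\}$. Both volume and area are denoted by $|\cdot|$, and $c$ is a positive constant that depends only on $M$ and may change from line to line. By \eqref{AC}, we can fix $s_1$ so that, for $r\ge s_1$,
\begin{equation}\label{curvature}
\na^2r^2\ge g,\qquad |\na^j\Rm|\le c\,r^{-2-j}\quad(j=0,1,2),
\end{equation}
and $\pa M_s$ has mean curvature greater than $1/(2s)$ for $s\ge s_1$. When \eqref{nonflat} holds, we also require that $|\Rm|\ge c^{-1}r^{-2}$ for $r\ge s_1$. By $\zeta_s$ we denote a cut-off function that vanishes on $M_s$, equals $1$ outside $M_{2s}$, and satisfies $|\na^j\zeta_s|\le c\,r^{-j}$ for $j\le2$.

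The link $L$ is Einstein with constant $N-2$. By the Bishop--Gromov theorem it is not the unit sphere, and hence the Lichnerowicz--Obata theorem gives
\begin{equation}\label{gap}
\lambda_1(L)>N-1 .
\end{equation}
Thus \cite[Theorem 1]{CEV} applies. It provides the canonical foliation and the following \emph{local uniqueness}: a graph $\{(s\,(1+f(\theta)),\theta):\theta\in L\}$ of constant mean curvature is a leaf, if $s$ is large and $\max|f|$ is small.

\begin{lem}[Outer barriers]\label{lem:barrier}
Let $s\ge s_1$ and let $S\subset M_s$ be compact and non-empty. Then $S$ is touched at some point, from the unbounded component of its complement, by a smooth piece of hypersurface whose mean curvature, for the normal pointing away from $S$, exceeds $1/(2s)$.
\end{lem}

\begin{proof}
We use Calabi's well-known device. Let $x\in S$ and $x'\in\pa M_s$ realize the distance $d$ between the two sets. Bend $\pa M_s$ slightly outwards around $x'$, keeping the tangency at $x'$ and the strict bound for the mean curvature. Then $x$ is not a focal point of the new hypersurface. Its inner parallel at distance $d$ is therefore smooth near $x$ and touches $S$ there. By the Riccati equation, the mean curvature does not decrease along the way.
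\end{proof}

A \emph{soap bubble} will be a bounded domain $\Om\subset M$ whose boundary $\Ga$ is smooth, connected and of constant mean curvature $1/R>0$.

\begin{rem}
Every closed connected embedded hypersurface $\Ga$ with non-zero constant mean curvature bounds a soap bubble. Indeed, $\Ga$ is two-sided. If it did not separate, $M$ would have a cyclic cover with at least two ends, and hence linear volume growth by \cite{CG}. Since $M$ has one end, one side of $\Ga$ is bounded. Lemma \ref{lem:barrier} gives the sign of the mean curvature.
\end{rem}

For a soap bubble we use the notations \eqref{torsion} and \eqref{deficit}, together with Weinberger's $P$-function \cite{We} in the form
$$
p=R^2+2u-|\na u|^2 .
$$
The tensor $E$ is trace-free. With a suitable sign convention for $\Rm$, and since $M$ is Ricci-flat, we have that
\begin{equation}\label{codazzi}
\na_mE_{ij}-\na_iE_{mj}=\Rm_{mijl}\,u^l,\qquad \dv E=0 ,
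\end{equation}
where $u^l$ are the components of $\na u$. Consequently,
\begin{equation}\label{p}
\na p=-2E\,\na u,\qquad \De p=-2|E|^2 .
\end{equation}
On $\Ga$, the equation for $u$ reads $\na^2u(\nu,\nu)+(N-1)u_\nu/R=N$, that is,
\begin{equation}\label{boundary}
E(\nu,\nu)=(N-1)\,\de/R .
\end{equation}

\begin{thm}[Identities for the deficit]
Let $\Om$ be a soap bubble, let $\rho\in C^\infty(M)$, and let $B$ be given by \eqref{def-B}. Then $\dv B=0$ and \eqref{fundamental} holds.
\end{thm}

\begin{proof}
Integrating $\dv(E\na u)=|E|^2$ and using \eqref{boundary} gives
$$
\int_\Om|E|^2=\frac{N-1}{R}\int_\Ga(R-\de)\,\de .
$$
Hence $\cD=(N-1)\int_\Ga\de=(N-1)(R|\Ga|-N|\Om|)$.

Next, $\dv B=\mathrm{Ric}(\na\rho)=0$ and $(N-1)\De\rho=N(N-1)-\tr B$. The tangential divergence of $\na\rho$ on $\Ga$ is $N-1-B(\nu,\nu)$. The first variation formula thus gives
$$
\int_\Ga\{N-1-B(\nu,\nu)\}=\frac{N-1}{R}\int_\Om\De\rho=\frac1R\int_\Om\{N(N-1)-\tr B\},
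$$
so that $\cD=R\int_\Ga B(\nu,\nu)-\int_\Om\tr B$. The proof is completed by the formula
\[
\int_\Ga u_\nu\,B(\nu,\nu)=\int_\Om\dv(B\na u)=\int_\Om(\tr B+B:E). \qedhere
\]
\end{proof}

The first part of the next lemma is a gradient bound of the type obtained by Payne and Philippin \cite{PP}.

\begin{lem}[Signs and linear bounds]\label{lem:signs}
For every soap bubble, $p\ge0$ in $\Om$ and $0\le\de\le R$ on $\Ga$. In particular, $|\na u|^2+2|u|\le R^2$ and $p\le R^2$. Moreover,
\begin{equation}\label{L1}
\int_\Ga p\le R\,\cD,\qquad \int_\Om p\le R^2\,\cD .
\end{equation}
Finally, if $s\ge s_1$ and $M_s\subset\Om$, then $s\le cR$.
\end{lem}

\begin{proof}
We have $u<0$ in $\Om$ and $u_\nu>0$ on $\Ga$. By \eqref{p}, $p$ attains its minimum at a point of $\Ga$, where $0\ge p_\nu=-2(N-1)u_\nu\de/R$. At that point $u_\nu\le R$, and so $p\ge0$. The pointwise bounds follow.

On $\Ga$ we have $p\le2R\de$, and $\int_\Ga\de=\cD/(N-1)$. This gives the first inequality in \eqref{L1}. The second follows from Green's formula
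$$
N\int_\Om p=\int_\Ga p\,u_\nu+2\int_\Om|u|\,|E|^2\le 2R^2\,\cD .
$$
If $M_s\subset\Om$, integrating \eqref{torsion} on $M_s$ gives $N|M_s|\le R\,|\pa M_s|$.
\end{proof}

The tensor $B$ need not be small in the compact part of $M$. The following lemma shows that $\Ga$ has comparatively little area there.

\begin{lem}\label{lem:core}
For all $s\ge s_1$ and $\ve>0$ there are $t$ and $R_0$ such that every soap bubble with $R\ge R_0$ satisfies $|\Ga\cap M_s|\le\ve\,|\Ga\cap M_t|$.
\end{lem}

\begin{proof}
Otherwise, there are soap bubbles with $R_j\ge j$ and $|\Ga_j\cap M_s|>\ve\,|\Ga_j\cap M_j|$. Divide the varifold of $\Ga_j$ by $|\Ga_j\cap M_s|$. A subsequence converges to a stationary varifold with total mass in $[1,1/\ve]$.

Let $\psi$ be smooth, bounded and non-decreasing, with $\psi(r)=0$ exactly for $r\le s_1$. The field $\psi(r)\na r^2$ grows linearly, and so, the mass being finite, it is admissible in the first variation formula. By \eqref{curvature}, its divergence along any hyperplane is at least $\psi$. Hence the varifold has compact support. By Lemma \ref{lem:barrier}, that support is touched from outside by a strictly mean convex hypersurface. This contradicts the maximum principle for stationary varifolds \cite[Theorem 1]{Wh}.
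\end{proof}

\section{Some estimates for the torsion function}\label{sec:estimates}

We shall often \emph{rescale}, that is, replace $g$, $r$, $u$, $\rho$ by $R^{-2}g$, $r/R$, $u/R^2$, $\rho/R^2$. Then $R$ becomes $1$ and $\cD$ becomes $R^{-N}\cD$, while $|E|$, $|B|$ and the bounds \eqref{curvature} are unchanged.

The first estimate is the reason why no rate is needed in \eqref{AC}. The Cauchy--Schwarz inequality would give it only with $1$ in place of $(R/r)^4$.

\begin{lem}[Slowly varying tensors are almost orthogonal to $E$]\label{lem:orthogonal}
Let $\Om$ be a soap bubble and let $s\ge\max(R,s_1)$. Let $A$ be a symmetric $2$-tensor that vanishes on $M_s$ and satisfies $|\na^jA|\le r^{-j}$ for $j=0,1,2$. Then
\begin{equation}\label{orthogonal}
\Big|\int_\Om A:E\,\Big|\le c\,\Big\{\cD+\int_{\Om\setminus M_s}(R/r)^4\Big\}.
\end{equation}
\end{lem}

\begin{proof}
We rescale, so that $|u|,|\na u|,p\le1$, and $r\ge1$ outside $M_s$. We write $a\approx b$ if $|a-b|$ is bounded as in \eqref{orthogonal}. The integrals over $\Om\setminus M_s$ of
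$$
|E|^2,\qquad r^{-4},\qquad r^{-2}|E|,\qquad p\,(1+|E|)
$$
are all $\approx0$, the last one by \eqref{L1}. Vector fields containing a factor $u$ will produce no boundary terms.

(i) \emph{If $|Y|\le c$ and $|\dv Y|\le c\,(1+|E|)$, then $\int_\Om E(\na u,Y)\approx0$.} In fact, by \eqref{p},
$$
2\int_\Om E(\na u,Y)=\int_\Om p\,\dv Y-\int_\Ga p\,\langle Y,\nu\rangle ,
$$
and \eqref{L1} applies.

(ii) \emph{If a $3$-tensor $T$ vanishes on $M_s$, $|T|\le c\,r^{-1}$ and $|\na T|\le c\,r^{-2}$, then}
$$
I(T):=\int_\Om u\,T_{mij}\,u^mE^{ij}\approx0 .
$$
We may assume that $T$ is either symmetric or antisymmetric in $m,i$. In the first case, let $Y_j=T_{mij}u^mu^i$, so that
$$
\na_lY_j=2\,T_{mlj}u^m+2\,T_{mij}u^mE^i_l+\na_lT_{mij}\,u^mu^i .
$$
Since $\dv E=0$, step (i) gives
$$
0=\int_\Om\dv(u\,EY)=\int_\Om E(\na u,Y)+\int_\Om u\,E^{lj}\na_lY_j\approx2I(T).
$$
In the second case, \eqref{codazzi} gives $T^{mij}\na_mE_{ij}=\langle V,\na u\rangle$, where $V_l=\frac12T^{mij}\Rm_{mijl}$ and $|\na V|\le c\,r^{-4}$. Hence
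$$
0=\int_\Om\na_m(u^2\,T^{mij}E_{ij})
=2I(T)+\int_\Om u^2\,\na_mT^{mij}E_{ij}-\frac13\int_\Om u^3\dv V\approx2I(T).
$$

(iii) \emph{We have $\int_\Om u\,A:E\approx0$.} This follows from (i), (ii) and the identity
$$
\dv(u\,EA\na u)=E(\na u,A\na u)+u\,A:E+u\,A:E^2+u\,\na_iA_{jm}\,u^mE^{ij}.
$$

(iv) Let $X=u\,\{(A:E)\na u-AE\na u\}$ and $Q_{ml}=A^{ij}\Rm_{mijl}$. By \eqref{codazzi},
\begin{multline*}
\dv X=|\na u|^2A:E-E(\na u,A\na u)+(N-1)\,u\,A:E-u\,A:E^2\\
+u\,u^m\na_mA_{ij}E^{ij}-u\,E(\na u,\dv A)+u\,Q(\na u,\na u).
\end{multline*}
The two terms with derivatives of $A$ are of the form treated in (ii). Since $|\na u|^2=1+2u-p$, integration and (i)--(iii) yield
$$
\int_\Om A:E\approx-\int_\Om u\,Q(\na u,\na u)
=\frac12\int_\Om u^2(\tr Q+Q:E)-\frac16\int_\Om u^3\dv\dv Q .
$$
Now $\tr Q=0$, because $M$ is Ricci-flat. Also, $|Q|\le c\,r^{-2}$ and $|\na^2Q|\le c\,r^{-4}$. The last expression is therefore $\approx0$.
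\end{proof}

Under \eqref{nonflat}, the remainder in \eqref{orthogonal} is in turn controlled by the deficit.

\begin{lem}[Curvature forces a deficit]\label{lem:lower}
Suppose that \eqref{nonflat} holds. There is $\Lambda\ge1$ such that, for every soap bubble and every $s\ge\max(\Lambda R,s_1)$,
$$
\int_{\Om\setminus M_s}(R/r)^4\le c\,\{\cD+|\Om\cap M_{2s}|\}.
$$
\end{lem}

\begin{proof}
We rescale and set $\zeta=\zeta_s$, $w=\zeta^2r^{-4}$, $a=\int_\Om w$ and $b=\cD+|\Om\cap M_{2s}|$. It is enough to show that $a\le c\,b$. The constants below do not depend on $\Lambda$.

Since $1=|\na u|^2-2u+p$, an integration by parts and \eqref{L1} give
$$
a=-\int_\Om u\,\{(N+2)w+\langle\na w,\na u\rangle\}+\int_\Om w\,p\le c\int_\Om w\,|u|+c\,b .
$$
By Young's inequality,
\begin{equation}\label{a}
a\le c\int_\Om w\,u^2+c\,b .
\end{equation}

Let $Z_{kl}=\Rm_{mijk}\Rm^{mij}{}_l$, so that $\tr Z\ge c^{-1}r^{-4}$, $|Z|\le c\,r^{-4}$ and $|\na Z|\le c\,r^{-5}$. We integrate $\dv(\zeta^2u^2Z\na u)$ and recall that $r\ge\Lambda$ on the support of $\zeta$. This gives
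$$
\int_\Om w\,u^2\le c\,\Big\{J+\sqrt{a\,\cD}+\frac a\Lambda+b\Big\},\qquad
J=\int_\Om\zeta^2|u|\,Z(\na u,\na u).
$$
By \eqref{codazzi}, $Z(\na u,\na u)=2\,\Rm^{mijl}u_l\,\na_mE_{ij}$. Therefore
$$
J=2\int_\Om E_{ij}\,\na_m(\zeta^2u\,\Rm^{mijl}u_l)\le c\int_\Om\zeta\,r^{-2}|E|\,(1+|E|)\le c\,(\sqrt{a\,\cD}+\cD).
$$
Thus \eqref{a} becomes $a\le c\,(\sqrt{ab}+a/\Lambda+b)$, and we conclude by taking $\Lambda$ large.
\end{proof}

Next, we describe the limits of soap bubbles with small deficit. In $\RR^N$, the torsion function was used for a similar purpose by Ciraolo and Maggi \cite{CM}. We add the vertex $o$ to $\cC$ and call $\{r<1\}$ the \emph{central ball}. We shall use the following consequence of the monotonicity formula: if hypersurfaces without boundary have uniformly bounded mean curvature and their area in an open set tends to zero, then they eventually avoid each compact subset of it.

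\begin{thm}[Limits of soap bubbles]\label{thm:limits}
Let $\Om_j$ be soap bubbles with $R_j\to\infty$ and $\cD_j=o(R_j^N)$. After rescaling and passing to a subsequence, there is an open set $U\subset\cC$ with the following properties.
\begin{enumerate}[(i)]
\item Each component of $U$ is either the central ball or a \emph{flat ball}, that is, a set isometric to $\{|y|<1\}\subset\RR^N$. On it, $u_j$ converges in $C^2_{loc}$, away from $o$, to $(r^2-1)/2$ or $(|y|^2-1)/2$, respectively.
\item Locally in $\cC\setminus\{o\}$, $\Om_j\to U$ in measure, and the area measure of $\Ga_j$ converges to the sum of those of the boundaries of the components.
\item If $U$ is the central ball, then $\Ga_j$ is a leaf for large $j$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Extended by zero, the functions $u_j$ are bounded and $1$-Lipschitz. A subsequence converges locally uniformly to a Lipschitz function $v$ on $\cC$, and we set $U=\{v<0\}$. By interior estimates, the convergence is in $C^2_{loc}(U\setminus\{o\})$. Since $\cD_j\to0$, \eqref{deficit} and \eqref{L1} give
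$$
\na^2v=g_\cC,\qquad |\na v|^2=1+2v\qquad\mbox{in } U\setminus\{o\}.
$$

Let $V$ be a component of $U$. If $o\in V$, integration along rays gives $v=v(o)+r\,f(\theta)+r^2/2$ near $o$, and $r f$ is harmonic. By \eqref{gap}, $f=0$, and then $v(o)=-1/2$. Continuing along rays, we see that $V$ is the central ball.

Suppose that $o\notin V$. The curves of steepest descent of $v$ are geodesics, along which $\sqrt{1+2v}$ decreases at unit rate. So each of them ends at a critical point in $V$. Critical points are non-degenerate minima, so that their basins are open, and hence there is only one, say $z$. Along unit speed geodesics from $z$ we have $v=(t^2-1)/2$ for $t<1$. Thus $\exp_z$ maps the unit ball diffeomorphically onto $V$. In polar coordinates, the equation $\na^2v=g_\cC$ says that the metric is Euclidean.

(ii) Let $\vp\in C_c^\infty(\cC\setminus\{o\})$. Since the integrals of $p_j$ and $\de_j$ tend to zero,
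\begin{align*}
\int_{\Om_j}\vp&=-\int_{\Om_j}u_j\,\{(N+2)\vp+\langle\na\vp,\na u_j\rangle\}+o(1),\\
\int_{\Ga_j}\vp&=\int_{\Om_j}\{N\vp+\langle\na\vp,\na u_j\rangle\}+o(1).
\end{align*}
The same formulas hold without error for $v$ on each component of $U$. As $\na u_j\to\na v$ weakly, the first one gives $\int_{\Om_j}\vp\to\int_U\vp$, and hence the convergence in measure. The second one then gives the convergence of the areas.

(iii) The area measures converge to that of $\{r=1\}$, with multiplicity one, and the mean curvatures equal $1$. By Allard's theorem \cite{All}, for large $j$ the hypersurface $\Ga_j$ contains a graph over $\{r=1\}$ that tends to zero in $C^1$. Being connected, $\Ga_j$ equals that graph, and local uniqueness applies.
\end{proof}

The last lemma of this section is a Euclidean computation, needed only for flat cones. Informally, it says that a sphere is attracted by the curvature at the center. For a symmetric $2$-tensor $S$, a $4$-tensor $W$ and a vector $a$, we write
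$$
(dS)_{mij}=\pa_mS_{ij}-\pa_iS_{mj},\qquad (Wa)_{mij}=W_{mijl}\,a^l .
$$

\begin{lem}[The sign for a flat ball]\label{lem:attraction}
Let $W\not\equiv0$ be a smooth trace-free field of algebraic curvature tensors on $\RR^N\setminus\{0\}$, homogeneous of degree $-N-2$, that satisfies the second Bianchi identity. Let $B_0$ be a smooth symmetric $2$-tensor on $\RR^N\setminus\{0\}$ with $dB_0=Wx$.

Let $V$ be the unit ball centered at $z$, $|z|>1$, and set $y=x-z$. If $E_0\in C^\infty(V)\cap L^2(V)$ is symmetric and
$$
\dv E_0=0,\qquad dE_0=Wy,\qquad E_0\,y=0,
$$
then $\int_V(B_0-E_0):E_0<0$.
\end{lem}

\begin{proof}
The field $W$ is divergence-free and harmonic. Set $K=B_0-E_0$, so that $dK=Wz$. With all integrals taken over $\{|y|<t\}$, $0<t<1$, we define
$$
F(t)=\int K:E_0,\qquad e(t)=\int|E_0|^2,\qquad \Phi(t)=\int z\cdot\na|E_0|^2 .
$$
Since $\dv E_0=0$ and $E_0y=0$, we have $\int E_0:\na Y=0$ for every vector field $Y$.

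By homogeneity, $d(x\cdot\na E_0)=Wx-(N+1)Wy$. Hence the symmetric tensor $K-NE_0-x\cdot\na E_0$ is annihilated by $d$, and so it is a Hessian. Multiplying it by $E_0$ and writing $x=y+z$, we obtain
\begin{equation}\label{F1}
2F=N e+t\,e'+\Phi .
\end{equation}

To get a second relation, we use the formulas
\begin{align*}
y\cdot\na (E_0)_{ij}&=W_{mijl}\,y^my^l-(E_0)_{ij},\\
y\cdot\na K_{ij}&=W_{mijl}\,y^mz^l-K_{ij}+\pa_i(Ky)_j,\\
z\cdot\na (E_0)_{ij}&=W_{mijl}\,z^my^l+\pa_i(E_0z)_j .
\end{align*}
Since $tF'=\int\dv\{(K:E_0)\,y\}$ and $W_{mijl}=W_{ljim}$, they give $tF'=(N-2)F+I_1+I_2$ and $\Phi=2I_1$, where
$$
I_1=\int W_{mijl}\,y^mz^lE_0^{ij},\qquad I_2=\int W_{mijl}\,y^my^lK^{ij}.
$$
We write $y^m=-\pa^m\phi$, with $\phi=(t^2-|y|^2)/2$, and integrate by parts. This shows that both $I_1$ and $I_2$ equal $\frac12\int\phi\,\langle Wy,Wz\rangle$. Thus $tF'=(N-2)F+\Phi$ and, by \eqref{F1},
$$
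(t^{-N}F)'=-t^{-N-1}(N e+t\,e')\le0 .
$$
Differentiating $E_0y=0$ gives $E_0(z)=0$, so that $t^{-N}F\to0$ as $t\to0$. The claim follows, unless $E_0\equiv0$.

In that case $Wy\equiv0$ in $V$, and the Bianchi identity gives $y\cdot\na W=-2W$. Since $W$ is bounded near $z$, it vanishes in $V$. By analyticity $W\equiv0$, which is excluded.
\end{proof}

\section{Uniqueness of large soap bubbles}\label{sec:uniqueness}

We can now prove the main result.

\begin{thm}[Soap Bubble Theorem for nowhere flat cones]\label{thm:main}
Let $M$ be a complete connected Ricci-flat manifold that satisfies \eqref{AC} and \eqref{nonflat}. There are a number $H_*>0$ and a compact set $K\subset M$ with the following property.

Let $\Ga\subset M$ be a closed connected embedded hypersurface with constant mean curvature $H\ne0$. If either
\begin{enumerate}[(i)]
\item $|H|\le H_*$, or
\item $\Ga\cap K=\emptyset$,
\end{enumerate}
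then $\Ga$ is a leaf of the canonical foliation.
\end{thm}

\begin{proof}
We take $\rho=r^2/2$ in \eqref{def-B}. By \eqref{AC}, $B$ is bounded, and for each $\ve\in(0,1)$ there is $s_\ve\ge s_1$ such that $|\na^jB|\le\ve\,r^{-j}$ outside $M_{s_\ve}$, for $j\le2$. If $s\ge\max(\Lambda R,s_\ve)$, Lemmas \ref{lem:orthogonal} and \ref{lem:lower} give
\begin{equation}\label{far}
\Big|\int_\Om\zeta_s\,B:E\,\Big|\le c\,\ve\,\{\cD+|\Om\cap M_{2s}|\}.
\end{equation}

\emph{Step 1: there is $s_2$ such that every soap bubble meets $M_{2s}$, for $s=\max(\Lambda R,s_2)$.} Take $s_2=s_\ve$ and suppose that $\Om\cap M_{2s}=\emptyset$. Since $\de\ge0$, \eqref{fundamental} and \eqref{far} give
$$
\cD\le c\,\ve\,\cD+\ve\int_\Ga\de\le c\,\ve\,\cD .
$$
For a small fixed $\ve$ this forces $\cD=0$, which contradicts Lemma \ref{lem:lower}.

\emph{Step 2: $\cD=o(R^N)$ as $R\to\infty$, uniformly among soap bubbles.} Fix $\ve$, let $R$ be large and take $s=\Lambda R$. We denote by $c_\ve$ constants that may also depend on $\ve$. The right-hand side of \eqref{far} is at most $c\,\ve\,(\cD+R^N)$. Next,
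$$
\int_{\Om\cap M_{2s}}|B|\,|E|\le\ve\,\cD+\frac1\ve\int_{M_{2s}}|B|^2\le\ve\,\cD+c\,\ve R^N+c_\ve .
$$
For the boundary term in \eqref{fundamental}, Lemma \ref{lem:core} provides $t=t(\ve)$ such that
$$
\int_\Ga\de\,|B|\le\ve\,\cD+c\,R\,|\Ga\cap M_{s_\ve}|\le\ve\,\cD+c\,\ve\,R\,|\Ga\cap M_t| .
$$
Since $R=\de+u_\nu$, we also have that
$$
R\,|\Ga\cap M_t|\le\int_\Ga\de+\int_\Om\dv\{(1-\zeta_t)\na u\}\le\cD+c_\ve R .
$$
Altogether, $\cD\le c\,\ve\,(\cD+R^N)+c_\ve R$, and the claim follows.

\emph{Step 3: case (i).} If the statement were false, there would be soap bubbles with $R_j\to\infty$, none of them bounded by a leaf. By Step 2, Theorem \ref{thm:limits} applies. There are no flat balls, by \eqref{nonflat}, and $U$ is not the central ball, by part (iii) of that theorem. So $U$ is empty.

For large $j$, the hypersurface $\Ga_j$ then avoids the annulus $\{R_j/4\le r\le2\Lambda R_j\}$. So does $\Om_j$, since its rescaled volume there tends to zero. Being connected, $\overline{\Om}_j$ lies either in $M_{R_j/4}$ or outside $M_{2\Lambda R_j}$. In the first case, Lemma \ref{lem:barrier} gives $1/R_j\ge2/R_j$. The second case contradicts Step 1.

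\emph{Step 4: case (ii).} By Step 3, we may assume that $R\le1/H_*$. If $\Ga$ avoids $M_s$, then $\Om$ either contains $M_s$ or is disjoint from it. For a large fixed $s$, Lemma \ref{lem:signs} excludes the first possibility and Step 1 the second.
\end{proof}

We turn to flat cones. Thus $\cC=\RR^N/G$, where $G\ne\{1\}$ is a finite subgroup of $O(N)$ that acts freely on the sphere. We assume that, for some $\gamma\in(0,1)$,
\begin{equation}\label{ALE}
g=g_\cC+k+O(r^{-N-\gamma}),
\end{equation}
with the corresponding bounds for all derivatives. Here, \emph{$k$ is trace-free, divergence-free and homogeneous of degree $-N$, and its linearized curvature $W$ is not identically zero.}

This assumption holds for every Ricci-flat ALE K\"ahler metric on a crepant resolution of $\mathbb{C}^m/G$, $G\subset SU(m)$. In fact, Joyce \cite{Jo} proved that the K\"ahler potential at infinity differs from the Euclidean one by $a\,r^{2-N}+O(r^{2-N-\gamma})$, with $a<0$. In particular, it holds for Kronheimer's spaces \cite{Kr}.

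\begin{thm}[Soap Bubble Theorem for ALE spaces]\label{thm:ALE}
Let $M$ be a complete connected Ricci-flat manifold that satisfies \eqref{ALE}, with $k$ as above. There is a compact set $K\subset M$ such that every closed connected embedded hypersurface of constant mean curvature that encloses $K$ is a leaf of the canonical foliation.
\end{thm}

\begin{proof}
By Lemma \ref{lem:barrier}, the hypersurfaces in question bound soap bubbles. Suppose that $\Om_j\supset M_{s_j}$ are soap bubbles not bounded by leaves, with $s_j=\min_{\Ga_j}r\to\infty$. We drop the index $j$ and pass to subsequences freely.

\emph{Step 1: choice of $\rho$.} As in Biquard and Hein \cite{BH}, we use a solution of $\De\rho=N$. By \eqref{ALE}, $\De(r^2/2)=N+O(r^{-N-\gamma})$. The theory of the Laplacian on ALE manifolds (see \cite{Jo}) then gives a solution on $M$ with
$$
\rho=r^2/2+b\,r^{2-N}+O(r^{2-N-\gamma}),
$$
and corresponding bounds for the derivatives. Hence $B=\na^2\rho-g=B_0+O(r^{-N-\gamma})$. The tensor $B_0$ is homogeneous of degree $-N$, trace-free and divergence-free, and $dB_0=Wx$.

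Since $2B\na\rho=\na(|\na\rho|^2-2\rho)$, the field $B_0x$ is closed. It is also divergence-free and homogeneous of degree $1-N$, and so it is a multiple of $\na r^{2-N}$. Thus, for some constant $\beta$,
\begin{equation}\label{beta}
B_0\,\pa_r=\beta\,r^{-N}\pa_r .
\end{equation}

We also note that $G$ fixes no non-zero vector, so that the lift of a vector field $X$ on an annulus $\{a<r<a'\}\subset\cC$ has mean zero. Therefore
\begin{equation}\label{poincare}
\|X\|_{L^2}\le c_{a,a'}\,\|\na X\|_{L^2}
\end{equation}
on that annulus. The same holds for all metrics that are $C^1$-close to $g_\cC$.

\emph{Step 2: the limit contains the central ball.} Since $B\in L^2(M)$ and $\max_\Ga|B|\to0$, \eqref{fundamental} gives $\cD\le c$. By Lemma \ref{lem:signs}, $s\le cR$.

Suppose that $s/R\to0$. As $|u|\le cRs$ on $M_s$, \eqref{L1} shows that the mean of $|\na u|^2/R^2$ on $\{s/2<r<s\}$ tends to $1$. The mean of $s^2|\na^2u|^2/R^2$ on the same set tends to $0$. This contradicts \eqref{poincare}, and hence $s$ and $R$ are comparable.

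From now on we rescale, and we apply Theorem \ref{thm:limits}. In a punctured neighborhood of $o$, the limit of $u$ is non-positive and has Laplacian $N$, and so it is negative. That neighborhood cannot lie in a flat ball, since by \eqref{poincare} it carries no non-zero parallel field. Thus $U$ consists of the central ball and of a locally finite family of flat balls in $\{r>1\}$. Moreover, $\Om\supset\{r\le t\}$ eventually, for each $t<1$. We shall prove that the family is empty, which contradicts Theorem \ref{thm:limits}(iii).

\emph{Step 3: a renormalized identity.} Let $\ve=R_j^{-N}$. Then $\ve^{-1}B\to B_0$ and $\ve^{-1}\Rm\to W$ away from $o$, and $|B|\le c\,\ve\,r^{-N}$. The function $h=u-\rho$ is harmonic in $\Om$, and $\na^2h=E-B$. Let $\zeta=\zeta(r)$ vanish for $r\le1/4$ and equal $1$ for $r\ge1/2$. Since $\dv B=0$, we can write \eqref{fundamental} as
\begin{equation}\label{renormalized}
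\int_\Om\big\{|\na^2h|^2+\zeta\,B:\na^2h+B(\na\zeta,\na h)\big\}
+\int_\Ga\big\{(N-1)\de^2-\de\,B(\nu,\nu)\big\}=0 .
\end{equation}
We have $\int_\Om\zeta|B|^2\le c\,\ve^2$. Also $\int_\Ga|B|^2\le c\,\ve^2$, because
$$
\int_\Ga r^{-2N}=\int_\Ga r^{-2N}\de+\int_\Om\dv(\zeta\,r^{-2N}\na u)\le c .
$$
Hence \eqref{renormalized}, \eqref{poincare} and Young's inequality give
\begin{equation}\label{eps2}
\int_\Om|\na^2h|^2+\int_\Om\zeta\,|E|^2+\int_\Ga\de^2\le c\,\ve^2 .
\end{equation}

\emph{Step 4: the boundary integral in \eqref{renormalized} is at least $-o(\ve^2)$.} Let $\vp$ be smooth and bounded, and vanish for $r\le1$. Integrating $\dv(\vp E\na u)$ and using \eqref{boundary} and \eqref{eps2}, we find that
\begin{equation}\label{flux}
(N-1)\int_\Ga\vp\,\de=\int_\Om E(\na u,\na\vp)+O(\ve^2).
\end{equation}
Let $\vp=\vp(r)$ increase from $0$ to $1$ on $[1,1+t]$, $0<t<1$. The flat balls meet $\{r<1+t\}$ in a set of volume at most $c\,t^{(N+1)/2}$. Thus
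$$
\limsup_{j\to\infty}\ \ve^{-1}\int_{\Ga\cap\{r>1+t\}}\de\le c\,t^{(N-3)/4}.
$$
The left-hand side is non-increasing in $t$ and $N\ge4$, and so it vanishes for every $t>0$.

Let $\Ga'=\Ga\cap\{r\le1+t_j\}$, where $t_j\to0$ slowly enough. Then $\int_{\Ga\setminus\Ga'}\de=o(\ve)$ and $|\Ga'|\to|L|$, the area of $\Ga'$ concentrating on $\{r=1\}$. For any test function $\vp$, we have $\int_\Ga\vp\,\langle\nu,\na r\rangle=\int_\Om\dv(\vp\na r)$. So Theorem \ref{thm:limits}(ii) also gives $\int_{\Ga'}|\nu-\na r|^2\to0$. By \eqref{beta},
$$
\int_{\Ga'}|\ve^{-1}B(\nu,\nu)-\beta|^2\to0 .
$$

Since $|B|^2=\dv(B\na\rho)$, the integral of $|B|^2$ on $\{r<1/2\}$ is $\ve\beta|L|+o(\ve)$. By \eqref{eps2}, the same is true for $|E|^2$. Hence $m=\int_{\Ga'}\de$ satisfies
$$
(N-1)\,m=\cD-o(\ve)\ge\ve\beta|L|-o(\ve),
$$
while $m=O(\ve)$ by \eqref{eps2}. The Cauchy--Schwarz inequality now gives
$$
\int_\Ga\big\{(N-1)\de^2-\de\,B(\nu,\nu)\big\}\ge m\,\Big\{\frac{(N-1)\,m}{|\Ga'|}-\ve\beta\Big\}-o(\ve^2)\ge-o(\ve^2).
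$$

\emph{Step 5: passage to the limit.} By \eqref{eps2}, the tensors $\ve^{-1}\na^2h$, extended by zero, converge weakly to some $S\in L^2(\cC)$, which vanishes outside $U$. On $\{0<r<1\}$, by \eqref{poincare}, $\ve^{-1}\na h$ converges weakly in $W^{1,2}_{loc}$ to a field $X$ with $\na X=S$. As $h$ is harmonic in $\Om$, the flux of $X$ through each set $\{r=t\}$ is zero. By \eqref{beta},
$$
\int_{\{r<1\}}\big\{\zeta\,B_0:S+B_0(\na\zeta,X)\big\}
=\lim_{t\to1^-}\beta\,t^{-N}\int_{\{r=t\}}\langle X,\pa_r\rangle=0 .
$$
We divide \eqref{renormalized} by $\ve^2$. Since $\ve^{-1}\zeta B\to\zeta B_0$ strongly in $L^2$, Step 4 and lower semicontinuity give
\begin{equation}\label{sum}
\sum_V\int_V(E_0-B_0):E_0\le0,\qquad E_0=S+B_0,
\end{equation}
where the sum runs over the flat balls.

We lift a flat ball $V$ to a unit ball in $\RR^N$, with center $z$, and set $y=x-z$. There, $E_0$ is the weak limit of $\ve^{-1}E$. By \eqref{codazzi}, $\dv E_0=0$ and $dE_0=Wy$, and so $E_0$ is smooth in $V$. By \eqref{p}, $E_0y=\na q$ for some $q\in W^{1,2}(V)$.

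The closure of $V$ meets the unit sphere and the closures of the other lifted balls in finitely many points. Let $\vp\in C^\infty(\overline V)$ vanish near those points. It can be extended to a $G$-invariant test function, supported in $\{r>1\}$, that vanishes on the lifts of the other flat balls. Then \eqref{flux} and Step 4 give $\int_V\langle\na q,\na\vp\rangle=0$. Such functions are dense in $W^{1,2}(V)$, and hence $E_0y=0$.

By Lemma \ref{lem:attraction}, every term in \eqref{sum} is positive. So there are no flat balls, and the proof is complete.
\end{proof}

For symmetric metrics, the conclusion takes the form of a symmetry result.

\begin{cor}[Symmetry of large soap bubbles]
Let $\Ga\subset M$ be a closed connected embedded hypersurface with constant mean curvature $H\ne0$.
\begin{enumerate}[(i)]
\item Let $M$ be $T^*S^n$, $n\ge3$, with Stenzel's metric \cite{St}, or the resolved conifold \cite{CO}, or one of the $G_2$ or $\mathrm{Spin}(7)$ manifolds of Bryant and Salamon \cite{BS}. If $|H|$ is small enough, or if $\Ga$ avoids a large enough compact set, then $\Ga$ is a principal orbit.
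\item Let $M$ be the Eguchi--Hanson space \cite{EH}, or the canonical bundle of $\mathbb{CP}^{m-1}$ with Calabi's metric \cite{Ca}. If $\Ga$ encloses a large enough compact set, then $\Ga$ is a principal orbit.
\end{enumerate}
\end{cor}

\begin{proof}
These metrics have cohomogeneity one. In (i) the link is homogeneous and is not a space form, so that \eqref{nonflat} holds. In (ii) we have \eqref{ALE}. The distant principal orbits have constant mean curvature, which is positive by Lemma \ref{lem:barrier}. They are therefore leaves, by Theorem \ref{thm:main} or \ref{thm:ALE}. Since they fill the end of $M$, all distant leaves are orbits, and the same theorems apply to $\Ga$.
\end{proof}

\begin{rem}
Some cases remain open. We do not treat cones that are not flat but have points of zero curvature, since Lemma \ref{lem:lower} degenerates along the corresponding rays. For ALE spaces, we have not excluded soap bubbles that fail to enclose $K$, and we make no claim if \eqref{ALE} does not hold with $W\not\equiv0$.
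\end{rem}

\end{document}
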